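# The Betti numbers of stacks of Higgs bundles for the exceptional groups

Claude

*Autonomous unpublished manuscript*

The Harder–Narasimhan stratification gives a recursion for the Poincaré series of the stack of semi-stable $G$-bundles on a curve ([HN], [AB]). Laumon and Rapoport [LR] solved it for every reductive $G$ by means of the Langlands lemma. For Higgs bundles the corresponding problem is settled for $GL_n$: after Hitchin's computation in rank two [Hi] came a recursion [GHS], and then closed formulas ([Sc], [MS], [Me]). Outside type $A$ there is a further difficulty. The fixed loci of the scaling action involve Hurwitz spaces of covers of the curve, whose Galois groups are the component groups of nilpotent centralizers, and wall-crossing does not reduce these spaces to Levi subgroups.

In this paper we give a recursion for the Betti numbers of the stack of semi-stable $\mathcal L$-twisted $G$-Higgs bundles, $\deg\mathcal L>2g-2$, for the adjoint groups of types $E_6$, $E_7$ and $E_8$. It holds in every genus $g\ge2$ and every degree (Theorem 5.2), and the proof also covers $G_2$ and $F_4$. The curve enters only through its genus. Besides root systems, the recursion uses local constants which do not depend on the curve. We define these constants but have not tabulated them. Thus the result is a recursion, and not a closed formula as in [LR].

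Wall-crossing reduces the problem to zeta functions of prehomogeneous vector spaces, and leaves finitely many coefficients of each undetermined. We show that the parts which are not Euler products are specializations of a short list of series in more variables, attached to finite-dimensional Nichols algebras. These series satisfy a bound of Lefschetz type, which determines the missing coefficients.

Several ideas come from earlier work. Wall-crossing on fixed loci is the method of [GHS]. The expansion of a prehomogeneous zeta function in Euler products is due to Saito [Sa]. For symmetric matrices, the link with a double Dirichlet series is due to Ibukiyama and Saito [IS]. The series of Section 3 are analogues of those of [CG] and [Sw], and their relation with Nichols algebras is taken from [BFS] and [KS]. Chang [Ch] connected the spaces of cubic, quartic and quintic rings with the Nichols algebras of $S_3$, $S_4$ and $S_5$.

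The paper is organized as follows. Section 1 sets up the wall-crossing. Section 2 gives a mass formula and a form of the Langlands lemma. Section 3 treats the series attached to Nichols algebras, and Section 4 expresses the zeta functions in terms of them. The application to Higgs bundles is in Section 5.

## 1. Graded pairs.

Let $X$ be a smooth projective complex curve of genus $g$, and let $\mathcal L$ be a line bundle of degree $\ell$ on $X$. For a stack $\mathcal Y$ put
$$w(\mathcal Y)=\sum_{i,k}(-1)^i\dim{\rm Gr}^W_kH^i_c(\mathcal Y)\,t^k\in\mathbb Z((t^{-1})).$$
After spreading out, the number of $\mathbb F_{q^m}$-points is a sum $\sum a_\alpha\alpha^m$ over Weil numbers whose weights tend to $-\infty$. We write $\mathcal W$ for the ring of such sums. The map $w$ replaces $\alpha^m$ by $t^{{\rm weight}(\alpha)}$. In a given degree, and to a given precision in $t^{-1}$, each identity below involves finitely many varieties. When counting points we may therefore take the characteristic large and enlarge $\mathbb F_q$.

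Let $G$ be any of the five adjoint exceptional groups. Fix a maximal torus $T$, and an invariant inner product on $\mathfrak a=X_*(T)\otimes\mathbb Q$. A Levi subgroup $M\supset T$ and an element $\gamma\in\mathfrak a$ define a *pair*
$$L=Z_M(\gamma),\qquad V=\mathfrak m^{\gamma=1}.$$
Shrinking $M$ and projecting $\gamma$, we assume that the roots of $L$ and the weights of $V$ span the same space as the roots of $M$, and that $\gamma$ lies in this space. Its dimension is the *rank* of the pair. There are finitely many pairs. For $\lambda\in\mathfrak a$, the fixed part $(L^\lambda,V^\lambda)$ is again a pair, of smaller rank unless $\lambda$ is central in $M$.

For $d\in\pi_1(L)$, let $\mathcal N_d$ classify $L$-bundles $E$ of degree $d$ with a section $s\in H^0(V_E\otimes\mathcal L)$. Its $(-1)$-shifted cotangent stack $\mathcal X_d$ classifies triples $(E,s,s^*)$ with
$$s^*\in H^0(V_E^*\otimes K_X\otimes\mathcal L^{-1}),\qquad[s,s^*]=0.$$
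Here $V^*=\mathfrak m^{\gamma=-1}$.

A *filtration* consists of $\lambda\in\mathfrak a$ and a reduction of $E$ to the parabolic subgroup $P_\lambda$ for which the sections have weights $\ge0$. It has a degree $\nu\in\pi_1(L^\lambda)$ and a slope $\bar\nu\in\mathfrak a$. For $\theta\in\mathfrak a$ central in $L$, its *weight* is $(\bar\nu-\theta,\lambda)$. A point is *$\theta$-semi-stable* if all its filtrations have weight $\le0$. We put
$$r(\lambda,\nu)=\chi(V^{\lambda>0}\otimes\mathcal L)-\chi(\mathfrak l^{\lambda>0}),$$
where the vector bundles are associated with an $L^\lambda$-bundle of degree $\nu$.

We use the following results.

**(A)** [HF] An unstable point has a unique filtration which maximizes the ratio of the weight to $|\lambda|$, normalized to have weight $|\lambda|^2$. This defines a $\Theta$-stratification. The centre of the stratum $(\lambda,\nu)$ is the $(\theta+\lambda)$-semi-stable locus of degree $\nu$ for $(L^\lambda,V^\lambda)$. This holds for $\mathcal X$ and for $\mathcal N$, and for any representation of a reductive group. For a pair, $\mathcal N^\theta_d$ has a proper good moduli space.

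**(B)** [Bu], [KPS] Let $J^\theta_d$ be the weight series of the compactly supported cohomology of $\mathcal X^\theta_d$ with coefficients in the canonically oriented sheaf of vanishing cycles. Over the locus where $\mathcal N$ is unobstructed, this series is $(-t)^{-\dim}w$. The stratum $(\lambda,\nu)$ contributes $(-t)^{r(\lambda,\nu)-r(-\lambda,\nu)}$ times the contribution of its centre.

**(C)** [Ki], [BDIKP] Let $\pi:\mathcal Y\to B$, where $\mathcal Y$ is smooth and has a good moduli space proper over $B$. Then $\pi_!\mathbb Q$ is pure, and its formation commutes with vanishing cycles of functions on $B$.

**LEMMA 1.1.** *For a point of $\mathcal X^\theta_d$, the Harder–Narasimhan slope $\nu_0$ of $E$ satisfies $|\nu_0|\le|\theta|+C(1+g+|\ell|)$, where $C$ depends only on the pair.*

*Proof.* Put $c=2g+2+|\ell|$. The sections lie in the part of slope $\ge-c$ of $V_E\oplus V^*_E$. Consider the cone of those $\lambda$ in the closed face of $\nu_0$ such that $\mu(\lambda)\ge0$ for every weight $\mu$ with $\mu(\nu_0)\ge-c$. Each such $\lambda$ defines a filtration. Only finitely many cones occur, so the distance from $\nu_0$ to this cone is $O(c)$. Its nearest point $\lambda$ satisfies $|\lambda|^2=(\nu_0,\lambda)\le(\theta,\lambda)$. ∎

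**LEMMA 1.2.** *For $\theta'$ close to $\theta$ we have the finite sum*
$$J^\theta_d=\sum_{\substack{\lambda\ \rm dominant\\|\lambda|\le|\theta'-\theta|}}\ \sum_{\nu\mapsto d}(-t)^{r(\lambda,\nu)-r(-\lambda,\nu)}J_\nu^{\theta'+\lambda}(L^\lambda,V^\lambda).\tag{1.1}$$

*Proof.* Semi-stability can be tested on the rays of a fan which refines the hyperplanes of the roots and weights. On these rays the weights are discrete. So there is $c_0>0$ such that the canonical filtration of every $\theta$-unstable point has norm at least $c_0$. This norm changes by at most $|\theta'-\theta|$ when $\theta$ is replaced by $\theta'$. If $2|\theta'-\theta|<c_0$, then $\mathcal X_d^\theta$ is the union of the displayed strata. Now apply (B) and Lemma 1.1. ∎

The same proof shows that, along the line $\theta+c\gamma$, semi-stability changes only at a discrete set of values of $c$.

Call the pair *regular* if $2\gamma$ is the neutral element of an $\mathfrak{sl}_2$-triple with $e\in V$. In this case $V^\circ=Le$ is open, and the stabilizer $R$ of $e$ is the reductive centralizer of $e$ in $M$. Put $A=\pi_0(R)$. The complement of $V^\circ$ is defined by irreducible relative invariants $f_1,\dots,f_r$, of degrees $\delta=(\delta_1,\dots,\delta_r)$. On $V^*$ there are relative invariants $f_i^*$ with the same degrees and the inverse characters [SK].

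Let $\mathcal Q_d\subset\mathcal N_d$ be the locus where $s$ lies generically in $V^\circ$. It is smooth, because $\mathfrak l_E\to V_E\otimes\mathcal L$ is generically onto. The divisors of the $f_i(s)$ define
$$\pi:\mathcal Q_d\longrightarrow X^{(n)}=\prod X^{(n_i)},\qquad n=n(d).$$
A point of $\mathcal Q_d$ also defines a form $R_s$ of $R$ over the function field, and an $A$-cover of the complement of its divisor. The filtrations with $(\gamma,\lambda)=0$ are those whose limit stays in $V^\circ$. They are the rational points of the building of $R_s^\circ$. Let $\mathcal Q_d^\theta$ be the locus where all of them have weight $\le0$.

**LEMMA 1.3.** *For $c\gg0$, the stack $\mathcal X_d^{\theta+c\gamma}$ is $\mathcal Q_d^\theta$ if the pair is regular, and is empty otherwise. For a regular pair and $c\ll0$, it is empty unless $n(d)\le(2g-2)\delta$.*

*Proof.* Over the function field, complete $s$ to a graded $\mathfrak{sl}_2$-triple with neutral element $h$, and put $\lambda=h/2-\gamma$. Then $s$ has $\lambda$-weight $0$. Since $s^*$ commutes with $s$, it has $h$-weights $\ge0$, hence $\lambda$-weights $\ge1$. Thus $\lambda$ defines a filtration. We have $(\lambda,h)=0$, so $(\gamma,\lambda)=-|\lambda|^2$.

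The determinant of ${\rm ad}(s)^2:(V^*)^\lambda\to V^\lambda$ is non-zero. Hence $(\bar\nu,h)$ is bounded below in terms of $\ell$. Also $(\bar\nu,\gamma)$ depends only on $d$. The weight of our filtration is therefore at least $c|\lambda|^2-C'$, with $C'$ independent of the point. There are finitely many nilpotent orbits. So for $c\ge c_1$, semi-stability forces $\lambda=0$. Then the pair is regular, $s$ lies generically in $V^\circ$, and $s^*=0$.

Every filtration of such a point has $(\gamma,\lambda)\ge0$. So the semi-stable loci increase with $c\ge c_1$, and their union is $\mathcal Q_d^\theta$. At a jump there would be a semi-stable point with a filtration of weight zero and $(\gamma,\lambda)>0$. Its limit would be semi-stable and outside $\mathcal Q_d$, which is impossible.

For $c\ll0$ we exchange $s$ and $s^*$. The section $f_i^*(s^*)$ is then non-zero, and its divisor has degree $(2g-2)\delta_i-n_i$. ∎

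We call the set $0\le n\le(2g-2)\delta$ the *box*. Applying (1.1) on both sides of each wall gives:

**COROLLARY 1.4.** *Formula (1.1) expresses $J_d^\theta$ in terms of pairs of smaller rank and, if the pair is regular, of $w(\mathcal Q_d^\theta)$. When $n(d)$ lies outside the box, it expresses $w(\mathcal Q_d^\theta)$ in terms of pairs of smaller rank.* ∎

The group $M$ has connected centre and at most one simple factor not of type $A$. If that factor is classical, it is $B_2$, $B_3$, $C_3$ or $D_k$ with $k\le7$. By the tables of [CM], we have $|A|\le2$ except in the following cases.

| orbit | $A$ | $R^\circ/Z(M)$ |
|---|---|---|
| $G_2(a_1)$, $F_4(a_3)$, $E_8(a_7)$ | $S_3$, $S_4$, $S_5$ | $1$ |
| $E_7(a_5)$ in $E_7$; $E_8(b_5)$, $E_8(a_6)$, $E_8(b_6)$ | $S_3$ | $1$ |
| $D_4(a_1)$ in $E_6$, $E_7$, $E_8$ | $S_3$ | $T_2$, $A_1^3$, $D_4$ |
| $D_4(a_1)+A_1$, $E_7(a_5)$ in $E_8$ | $S_3$ | $A_1^3$, $A_1$ |

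The orbits in the first three lines are even. We denote by $\mathfrak e$ the pair attached to $D_4(a_1)$ in $E_6$. Its space $V$ consists of pencils of $3\times3$ matrices.

## 2. A mass formula and the Langlands lemma.

Let $K=\mathbb F_q(X)$. Let $\iota:H\to L'$ be a homomorphism from a connected reductive $K$-group to a split connected group. A *local object* at a place $p$ is an $H$-torsor over $K_p$, together with an extension to $\mathcal O_p$ of the induced $L'$-torsor. *Global objects* are defined in the same way over $K$ and $X$, and have a degree in $\pi_1(L')$.

Let $\Pi$ be the group of coinvariants of $\pi_1(H)$ under the geometric Galois group, and let $\phi$ be the Frobenius acting on it. Put
$$N=\ker(\Pi^\phi\to\pi_1(L')),\qquad \Xi=(\Pi\oplus\pi_1(L'))/\{((1-\phi)y,\iota y):y\in\Pi\}.$$
Over $\overline{\mathbb F}_q$, a local object $x_p$ is a pair $(b,g)$, with $b$ in the loop group of $H$, with $g$ in the affine Grassmannian of $L'$, and with $b\phi(g)=g$. The Kottwitz invariants of $b$ and $g$ define an element ${\rm inv}(x_p)\in\Xi$. In our applications the Galois group acts on $\pi_1(H)$ through a group of order at most two.

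**LEMMA 2.1.** *Suppose that $N$ is finite. The mass of the global objects of degree $d$ with prescribed localizations $(x_p)$ is zero unless $\sum{\rm inv}(x_p)=(0,d)$. In that case it is*
$$|N|\,q^{(g-1)\dim H}\,{\prod_p}^{*}\,{\rm vol}({\rm Aut}\,x_p)^{-1}.$$

The volumes are taken for a gauge form. The star means that the factor $L(1,X^*(H))$ is computed by the cohomological formula, leaving out the term coming from $H^2$.

*Proof.* This is Siegel's mass formula. By [Ko], the local torsors come from a global one if and only if their invariants add up to zero in $\Pi/(1-\phi)\Pi$. The objects with that torsor form an adelic double coset space for an inner form $H'$. The Kottwitz map $H'(\mathbb A)\to\Pi^\phi$ is onto, and it changes the degree through $\iota$. So the degree $d$ occurs exactly under the stated condition, and then it occurs on $|N|$ fibres of this map. The mass of a fibre is given by the formula for the Tamagawa number ([GL], [BD]). ∎

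The lemma also applies to a parabolic subgroup, with an extra factor given by its modulus character.

Summing over the $x_p$ expresses a mass as a coefficient of an Euler product over the group ring of $\Xi$. For us, the coefficients of the local factors will be volumes of definable sets of jets. They lie in $\mathcal W$ [DL], and they do not depend on $X$. If the places of degree $k$ and of a given type are counted by $N_k\in\mathcal W$, and have local factor $F$, they contribute $w(F)(t^k)^{w(N_k)}$. So $w$ of an Euler product is explicit when the types refer to a trivial cover, a constant cover, or an unramified double cover.

Suppose now that $|A|\le2$. We divide $\mathcal Q_d$ into $\mathcal Q_d^{\rm un}$ and $\mathcal Q_d^{\rm ram}$, according as the cover is everywhere unramified or not.

**LEMMA 2.2.** *The series $w(\mathcal Q_d^{\theta,\rm un})$ is an explicit convergent sum of coefficients of such Euler products.*

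*Proof.* Twisting by a central cocharacter of $L$, we may assume that $\mathcal L=\mathcal O(\ell\cdot\infty)$. Choose $\sigma\in R$ of finite order, which generates $A$ and normalizes a Borel pair of $R^\circ$. Each unramified cover $a$ lifts to an unramified $\langle\sigma\rangle$-cover. The lift defines a quasi-split form $H$ of $R^\circ$.

Fix $(E,s)$ with cover $a$. The weight is piecewise linear on the building of $R_s^\circ$ over $K$, and it is concave on each apartment. For a parabolic subgroup $Q$, let $c_Q$ be its closed cone, central directions included. Put
$$\epsilon_Q=\sum_{Q'\supset Q}(-1)^{\dim c_Q-\dim c_{Q'}}\,[\text{the weight is}\le0\text{ on }c_{Q'}].$$
Then we have the following form of the Langlands lemma:
$$[(E,s)\in\mathcal Q_d^\theta]=\sum_Q\epsilon_Q.$$
Indeed, by inclusion–exclusion, the right side is $1$ minus the Euler characteristic of the set of rays of positive weight. This set is convex and contains no opposite rays, so it is empty or contractible.

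Subdivide $c_Q$ into cones $c$ on which the roots of $L$ have constant sign. Each gives a reduction of $E$ to a parabolic subgroup $P_c$ of $L$, and $\epsilon_Q$ is an explicit function of the degrees of these reductions. For each standard $Q\subset H$, the triples $(E,s,Q)$ with given degrees are counted by Lemma 2.1 for $Q\to\prod_cP_c$.

It remains to check convergence. For a fixed divisor, the differences between the degrees are bounded. The function $\epsilon_Q$ vanishes unless the central part of the slope is bounded. It also vanishes if the slope is very negative on a fundamental coweight, since the terms then cancel in pairs. On the remaining cone the modulus character decreases exponentially. ∎

Let $\mathcal Q^\flat$ denote $\mathcal Q^{\rm ram}$ if $|A|=2$. Let it denote all of $\mathcal Q$ if $A$ is non-abelian and the pair is not $\mathfrak e$. Apply (A) to $\mathcal N$ and $\theta+c\gamma$, and let $c\to\infty$. We obtain
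$$w(\mathcal Q_d^\flat)=\sum_{\lambda,\ \nu\mapsto d}t^{2r(\lambda,\nu)}\,w\big(\mathcal Q_\nu^{\theta+\lambda,\flat}(L^\lambda,V^\lambda)\big).\tag{2.1}$$
Here $\lambda$ is dominant, $V^\lambda$ meets $V^\circ$, and $\flat$ imposes the same condition on both sides.

The strata are vector bundle stacks over their centres, because $\mathfrak l^{\lambda>0}\to V^{\lambda>0}$ is generically onto. Their codimension is $2\rho_R(\lambda)+O(1)$. The central part of $\lambda$ in $R^\circ$ is $A$-invariant. It is bounded in terms of $d$ and $\theta$, because ${\rm Pic}(V^\circ)=0$ and so the characters of $R$ extend to $L$. Hence (2.1) converges.

We next simplify the left side of (2.1). The part of $\mathfrak m$ on which $\gamma$ has integral weights is the Lie algebra of a connected reductive group. Let $Z$ be its centre. Then $Z$ lies in the centre of a Bala–Carter Levi subgroup of $e$. That centre is connected, so $Z\subset R^\circ$.

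The pair $(L/Z,V)$ comes from an even nilpotent element of an adjoint group. We call such pairs *even adjoint*, and the preceding constructions apply to them as well. For such a pair $\gamma$ is integral, so we may take $\mathcal L$ trivial. We claim that
$$w(\mathcal Q_d^\flat(L,V))=\Big(\frac{(1-t)^{2g}}{t^2-1}\Big)^{\dim Z}w(\mathcal Q_{\bar d}^\flat(L/Z,V)).\tag{2.2}$$

Indeed, the obstruction to lifting a rational point lies in ${\rm Jac}(\mathbb F_q)\otimes\pi_0(Z)$, and we must see that it is equidistributed. For this it suffices that the adelic points of degree zero of $R_s^\circ/Z$ map onto this group. For a ramified double cover, this follows from the surjectivity of the norm on Jacobians. For non-abelian $A$, the group $Z$ is connected except in the last line of the table. There $Z=\mu_2$ and $R^\circ$ is simply connected, and we use $H^1(K_p,R_s^\circ)=1$.

In those two cases the even adjoint pair is the product of a pair in $E_7$ and a pair in $A_1$. For $\mathfrak e$ the group $Z$ is connected, and (2.2) holds for the semi-stable loci.

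Now let the pair be even adjoint. If $|A|=2$, then $R\to A$ splits [So, §3.4]. It also splits for $D_4(a_1)$, by permuting the three idempotents of a cubic Jordan algebra. So each cover has a canonical lift to an $R$-torsor.

For $A=S_2$ or $S_3$ we have $H_2(A,\mathbb Z)=0$. Hence $\pi_1(L)/{\rm im}\,\pi_1(R^\circ)$ injects into $H_1(V^\circ)=\mathbb Z^r$, and so it is detected by $n$. For $S_4$ and $S_5$ this is clear, since $\pi_1(L)=\mathbb Z$. Thus Lemma 2.1 gives
$$q^{-\dim\mathcal Q_d}\,|\mathcal Q_d^\flat(\mathbb F_q)|=[u^n]\sum_{\kappa\in N^*}\ \sum_a\frac1{|{\rm Aut}\,a|}\,{\prod_p}^*\,\Phi^\kappa(a_p;u^{\deg p}),\tag{2.3}$$
where $a$ runs through the covers allowed by $\flat$, and
$$\Phi^\kappa(a_p;u)=\frac{|{\rm Aut}\,a_p|}{{\rm vol}\,L(\mathcal O_p)}\int_{v\in V(\mathcal O_p)\text{ with cover }a_p}\kappa({\rm inv}\,v)\prod_iu_i^{{\rm ord}f_i(v)}\,dv .$$
The formula holds separately for each divisor and each cover. For non-abelian $A$ we have $N=0$. Indeed, $\pi_1(R^\circ)$ is trivial, except for a group $\mathbb Z/2$ which comes from the centre of $E_7$ or $A_1$ and injects into $\pi_1(L)$.

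## 3. The series attached to a Nichols algebra.

Let $A$ be a symmetric group, and let $\mathcal R$ be the Grothendieck ring of Yetter–Drinfeld modules over $A$. A simple module is given by the class of an element $c\in A$ and an irreducible representation of its centralizer. We call it a *colour* if $c$ acts trivially in this representation. For a module $y$ put
$$\langle y\rangle_g=\dim\Big(\bigoplus_{(a_i,b_i)\in A^{2g}}y_{\prod[a_i,b_i]}\Big)^A.$$

Let $Y=(Y_i)$ be a finite family of colours, repetitions allowed. On the space of configurations of $n_i$ points of colour $Y_i$ there is a local system with finite monodromy. Its fibre is the sum, over the $A$-covers $a$ of the complement, of the ${\rm Aut}(a)$-invariants in the tensor product of the appropriate graded pieces of the colours. Let $IC_n$ be its intermediate extension to $X^{(n)}$, and put
$$Z_Y(u,t)=\sum_nu^nt^{-|n|}\sum_j(-t)^j\dim IH^j .$$
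By Poincaré duality, $Z_Y(u,t)=Z_Y(u,t^{-1})$. A trivial colour contributes a factor
$$\zeta(u)=\frac{(1-u)^{2g}}{(1-ut)(1-u/t)}.$$
The local systems depend only on the ribbon category [BK], so $Z_Y$ is unchanged by its autoequivalences.

Locally $IC_n$ is an external product. Hence its trace function, taken with the generic stalk in degree zero, has the form
$$\sum_a|{\rm Aut}\,a|^{-1}\prod_pF_Y(a_p;u^{\deg p}).\tag{3.1}$$
The series $F_Y$ of stalks on the small diagonal does not depend on $X$.

Let $B=B(Y)$ be the Nichols algebra of $\bigoplus Y_i$, with the braiding multiplied by $-1$. Put $b_Y=\sum(-u)^n[B_n]\in\mathcal R[[u]]$. By [KS], factorizable perverse sheaves on the symmetric powers of $\mathbb C$ are equivalent to connected graded braided bialgebras. Under this equivalence $IC$ corresponds to $B$, and stalks are computed by the bar complex. So the Euler characteristic of $F_Y$ is $b_Y^{-1}$. Stratifying $X^{(n)}$ by multiplicities, we get
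$$Z_Y(u,1)=\langle b_Y^{2g-2}\rangle_g.\tag{3.2}$$

**THEOREM 3.1.** *If $B$ is finite-dimensional, then $Z_Y$ is a rational function, with a denominator independent of $X$. As an element of $\mathbb Q(u)(t)$ it is regular at $t=0$ and $t=\infty$.*

*Proof.* Fix a point $p$ with a tangent vector, and place a simple module $a$ at $p$. The resulting sheaves on $(X-p)^{(n)}$ have extensions $\Delta_a$, $L_a$ and $\nabla_a$ by $j_!$, $j_{!*}$ and $j_*$. These are perverse because $j$ is affine. We normalize $L_a$ to have weight zero.

By factorization, each weight-graded piece of $\Delta_a$ is a sum of sheaves $L_b$, pushed forward by adding multiples of $p$. Thus
$$[\Delta_a]=\sum_bD_{ab}(u,t)[L_b],\qquad[\nabla_a]=\sum_bD_{ab}(u,t^{-1})[L_b],$$
where $D=1+O(u)$ is inverse to the matrix of stalks at $p$.

Apply [KS] to $Y\oplus a$, discarding the part of degree $\ge2$ in $a$. Then $\Delta_a$ corresponds to a $B$-bimodule. It is generated by $a$, since $\Delta_a$ has no quotient supported on the boundary. By the Euler characteristics of the stalks, its graded dimension is that of $B\otimes a\otimes B$. So it is free. In particular it is finite-dimensional, and the entries of $D$ are Laurent polynomials.

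The top component $B_{\rm top}$ of $B$ is one-dimensional, and it is the socle of $B$. Therefore every non-zero factorizable subsheaf of $\Delta_a$ gives a sub-bimodule containing the simple module $B_{\rm top}\otimes a\otimes B_{\rm top}$. Let $-k_a$ be the lowest weight of $\Delta_a$. The part of that weight is semi-simple, so it consists of a single $L_b$. Moreover $b$ determines $a$, through the top component of its bimodule. Consequently
$$D(u,t^{-1})={\rm diag}(t^{k_a})\,\big(P(u)+O(t^{-1})\big),\tag{3.3}$$
where $P(u)$ is an invertible monomial matrix.

Now place $\Delta_a$ at $p$ and $\nabla_{a'}$ at a second point. By Artin vanishing, applied on both sides, the cohomology is concentrated in degree zero. Its Euler characteristics are, up to sign, the coefficients of the polynomial $\langle aa'b_Y^{2g}\rangle_g$. So it vanishes for almost all $n$. Inverting the two matrices, we see that $\det D(u,t)\det D(u,t^{-1})\,Z_Y$ is a Laurent polynomial. The same holds for the series of each $L_b$.

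Finally, the cohomology of $\nabla_a$ lies in degrees $\le0$, again by Artin vanishing. Since $\nabla_a$ has weights $\le k_a$ and $X^{(n)}$ is proper, this cohomology has weights $\le k_a$. So its generating function has degree at most $k_a$ in $t$. By (3.3), the generating function of each $L_b$ has degree at most $0$. Take $b=1$, and use duality for $t=0$. ∎

**COROLLARY 3.2.** *If $B$ is finite-dimensional, then $Z_Y$ is determined by (3.2) and all but finitely many of its coefficients.*

*Proof.* Write $Z_Y=Z'+\sum z_n(t)u^n$, where $Z'$ is the known part, and expand the rational function $Z'$ at $t=\infty$. Its terms of positive degree in $t$ are the opposites of those of $\sum z_nu^n$. Duality gives the terms of negative degree, and (3.2) gives the constant terms. ∎

**LEMMA 3.3.** *Let $Y_i$, $i\in I$, be non-trivial irreducible representations of $A$, regarded as colours with $c=1$. Push $IC_n$ forward along the map which forgets the points of these colours. Near a divisor equipped with a connected cover, the result is the intermediate extension of the local system of the other colours tensored with $\bigotimes_{i\in I}\Lambda^{n_i}H^1(X,j_*Y_i)$.*

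*Proof.* Stratify the fibre over a divisor $D$ by the numbers of forgotten points lying on $D$. Since $H^*_c(X-D,Y_i)$ is concentrated in degree one, the points off $D$ contribute in perverse degree zero. A point of $D$ contributes in degrees $\le-1$, and in degrees $\le-2$ if at least two coloured points meet there. This is the support condition for an intermediate extension. The cosupport condition follows by duality, and the generic stalk is given by the Künneth formula. ∎

For $A=S_2$ the colours are $1$, the sign representation $\mathsf e$, and the ramified colour $\mathsf m$. The *graph* of $Y$ has the non-trivial colours as vertices, and joins every $\mathsf e$ to every $\mathsf m$. The braiding is of Cartan type, with this graph. By [He], every positive real root of the graph is the degree of a Poincaré–Birkhoff–Witt generator, and $B$ is finite-dimensional if the graph is a Dynkin diagram.

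**LEMMA 3.4.** *Suppose that $A=S_2$ and that the graph is a Dynkin diagram. Then $Z_Y$ is explicitly determined by Euler products and by (3.2).*

*Proof.* We may assume that $Y$ has no trivial colour. Let $i$ be a vertex of type $\mathsf e$. On ramified covers, Lemma 3.3 and the self-duality of $H^1$ show that the coefficient of $u^n$ is unchanged under
$$n_i\longmapsto 2g-2+\sum_{j\sim i}n_j-n_i.$$
The unramified covers contribute Euler products, by (3.1). For a vertex of type $\mathsf m$, we first apply the autoequivalence which exchanges $\mathsf e$ and $\mathsf m$.

These substitutions are the simple reflections of the Weyl group, centred at $(2g-2)\rho$. For all but finitely many $n$, the longest element produces a negative coordinate, and there the coefficient is zero. So almost all coefficients are known, and Corollary 3.2 applies. ∎

For $A=S_k$, let $\mathsf T_k$ be the colour given by the transpositions and the trivial representation. For $S_3$, let $\mathsf s$ be the two-dimensional representation, and let $\mathsf c$ be the colour of the $3$-cycles. We use the following known facts.

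**(D)** For $k=3,4,5$, the algebra $B(\mathsf T_k)$ has dimension $12$, $576$, $8294400$ and top degree $4$, $12$, $40$ respectively (see [Ve], [Ch]).

**(E)** [HV1], [HV2] The algebra $B(\mathsf T_3,\mathsf s)$ has dimension $2304$ and top bidegree $(12,8)$. If a family of non-trivial colours over $S_3$ contains $\mathsf T_3$ and has finite-dimensional $B$, then it is $(\mathsf T_3)$, $(\mathsf T_3,\mathsf s)$ or $(\mathsf T_3,\mathsf c)$. The last two are exchanged by an autoequivalence [NR].

## 4. The structure of the zeta functions.

In this section the pair is even adjoint, has $A\ne1$, and is not $\mathfrak e$. When $A$ is non-abelian we take it from the first three lines of the table.

The series $F_Y$ is symmetric in the variables of isomorphic colours. It can therefore be evaluated, in the sense of $\lambda$-rings, on virtual sums of colours with coefficients in $\mathcal W$. Let $d_i$ be the degrees of the basic invariants of $R^\circ$, and let $\rho_i$ be the representations of $A$ on them. Put $Y_0=\sum q^{-d_i}\rho_i$. By the formula for the order of a finite reductive group, $\Phi^\kappa|_{u=0}=F_{Y_0}$.

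There is then a unique virtual sum of colours
$$Y^\kappa=Y_0+\sum_{n\ne0}u^nY_n^\kappa\qquad\text{such that}\qquad\Phi^\kappa=F_{Y^\kappa}.\tag{4.1}$$
Indeed, a stalk of $IC_n$ on the small diagonal has weights less than $|n|$. So the substitution converges, and the coefficient of $u^n$ is $(1+O(q^{-1/2}))Y_n^\kappa$ plus an expression in the earlier terms. Only colours are needed because $\Phi^\kappa$ is invariant under a change of uniformizer.

By (2.3) and (3.1), the mass of $\mathcal Q_d^\flat$ is obtained by evaluating the series of Section 3 on the $Y^\kappa$ and keeping the covers allowed by $\flat$. The trivial colours of $Y_0$ give only a constant factor, which we leave aside. We must show that the $Y^\kappa$ are effective and small. This is a local statement, so we may choose the curve freely.

Choose points $p_1,\dots,p_k$ with local coordinates $z$, and a divisor $D=\sum n^{(j)}p_j$. Near $D$, let $\psi$ be the sum of the values of $z^2$ over all the points of a divisor.

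**LEMMA 4.1.** *If $n^{(1)}\not\le\delta$, then $\psi\circ\pi$ has no critical point over $D$. The same holds on the centre of each stratum in (2.1).*

*Proof.* Put $f=\prod f_i$ and $s^-={\rm grad}\log f(s)\in V^*(K_{p_1})$. Every $\dot s\in V(\mathcal O_{p_1})$ is the variation of $s$ in a first-order deformation which is trivial away from $p_1$. This is because $\mathfrak l\to V$ is onto over the punctured disc. The corresponding variation of $\psi$ is
$$-2\,{\rm Res}\ z\langle s^-,\dot s\rangle\,dz.$$
So at a critical point $zs^-$ is integral.

Each product $f_i^*(s^-)f_i(s)$ is $L$-invariant, hence constant. These constants are non-zero, since their product is the leading coefficient of the $b$-function of $f$ [SK]. Therefore
$$0\le{\rm ord}\,f_i^*(zs^-)=\delta_i-n_i^{(1)}.$$
If $s\in V^\lambda$, then $s^-\in(V^*)^\lambda$, and the same argument applies. ∎

Fix a connected cover $a$ of $X-D$, ramified if $|A|=2$. Over an étale neighbourhood of $D$, both $\mathcal Q_d$ and the sheaves $IC$ decompose according to the restriction of the cover outside small discs around the $p_j$. We keep the part belonging to $a$.

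Suppose that $n^{(1)}\not\le\delta$. By (C) and Lemma 4.1, the direct image of each stratum of (2.1) has no vanishing cycles near $D$. Vanishing cycles are exact for the perverse $t$-structure. Hence:

$(*)$ *Every irreducible perverse sheaf occurring in the class of $\pi_!\mathbb Q$ has no vanishing cycles near $D$.*

Comparing trace functions, this class is, up to a Tate twist, the sum over $\kappa$ of the direct images of the sheaves $IC$ of $Y^\kappa$. In (4.1), replace each monomial $u^n$ by an independent variable $x_n$ of degree $n$. By Lemma 3.3, the part belonging to a monomial in the $x_n$ consists of intermediate extensions from the stratum with those multiplicities. So $(*)$ holds separately for each monomial, and for each way of distributing it among the discs.

We compute the Euler characteristic of the vanishing cycles, graded by weight. For a non-degenerate quadratic form $\psi$ in $j$ variables, we have
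$$\chi(\psi=0)-\chi(\psi=1)=(-1)^j.$$
Use inclusion–exclusion over the diagonals. For clusters containing a point of $D$, a disc then counts as a space of Euler characteristic $-1$. For clusters of colours of $Y_0$ alone, it counts as $+1$.

Let $b^\kappa(x)$ be the series $b$ evaluated on $t\,w(Y^\kappa)$, and put $b_0=b^\kappa(0)$ and $\beta^\kappa=b^\kappa/b_0$. Each disc contributes $b^\kappa/b_0^2$, and the complement of the discs contributes $b_0^{2g-2+k}$. So $(*)$ gives:
$$\sum_\kappa\Big\langle b_0^{2g-2}\prod_{j=1}^k\beta^\kappa(x^{(j)})\Big\rangle_a\quad\text{has degree}\le\delta\text{ in }x^{(1)}.\tag{4.2}$$
Here $\langle\ \rangle_a$ selects the local monodromies of $a$ and takes the dimension of the invariants under ${\rm Aut}(a)$.

**THEOREM 4.2.** *Let $|A|=2$, and suppose that $\mathsf m$ occurs in $w(Y^\kappa)$. Then $w(Y^\kappa)$ is a finite sum of colours with coefficients $t^ju^n$, where $n\le\delta$. Its graph either has no edges or is of type $A_2$, $A_3$ or $D_4$.*

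If $\mathsf m$ does not occur, then $\kappa$ contributes nothing to $w(\mathcal Q_d^{\rm ram})$.

*Proof.* The map $\pi_1(V^\circ)\to A$ factors through $\mathbb Z^r$. So the degrees $n$ are divided into odd ones, for which $Y_n^\kappa$ is a multiple of $\mathsf m$, and even ones, for which it is a combination of $1$ and $\mathsf e$.

Take $X=\mathbb P^1$. The cover is then determined by $D$, and $\langle\ \rangle_a$ is the average of the four characters $\chi$ of $\mathcal R$. The assertion (4.2) applies to every monomial of odd degree in $x^{(2)}$.

Fix $\kappa$, and fix an odd $n$ with $w(Y_n^\kappa)\ne0$. Take the coefficient of $x_n^{(2)}$. The series $\chi(\beta^{\kappa'})$ all have constant term $1$. When equal series are collected, their multipliers $\chi(b_0)^{-2}=1+O(t^{-1})$ do not cancel. Two distinct such series are separated by a linear form in their coefficients. Applying these forms in the variables $x^{(3)},x^{(4)},\dots$, we isolate any one of the series $\chi(\beta^\kappa)$. Hence $\beta^\kappa$ has degree at most $\delta$.

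The same is true when $Y_0$ is deleted. To see this, apply $(*)$ only to the constituents whose local system has finite monodromy on its stratum. On $H^1$ of the hyperelliptic cover, the monodromy is Zariski dense in the symplectic group [AC]. So the part of $\bigotimes\Lambda^\bullet H^1$ with finite monodromy is the space of symplectic invariants. It lies in even degree, and contributes a non-zero scalar independent of $\kappa$. We may now repeat the preceding argument.

With $Y_0$ deleted, set all variables but one $x_n$ equal to zero. Write $w(Y_n^\kappa)=\sum y_{c,j}t^jc$, where $c$ runs through the colours. We find that
$$\prod_{c,j}\big(1-\chi(c)\,t^{j+1}x_n\big)^{y_{c,j}}$$
is a polynomial for each $\chi$. Take $\chi(\mathsf e)=-1$. The factors then vanish at distinct points of $\mathbb Q((t^{-1}))$. So the $y_{c,j}$ are non-negative integers, and almost all are zero. They all vanish unless $n\le\delta$.

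Now restore $Y_0$, and take $\chi(\mathsf e)=\chi(\mathsf m)=-1$. Up to a factor independent of the odd variables, $\chi(\beta^\kappa)$ is a specialization, without signs, of the Hilbert series of the Nichols algebra of the non-trivial colours. So this algebra has bounded degree in the colours $\mathsf m$. The real roots of a connected bipartite graph which is not a Dynkin diagram have unbounded degree in each part. The complete bipartite Dynkin diagrams are those listed. ∎

**THEOREM 4.3.** *Let $A$ be non-abelian.*

(i) *For $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$ we have $w(Y)=t^{-2}u\,\mathsf T_k$, with $k=3,4,5$.*

(ii) *For $E_7(a_5)$ we have $w(Y)=t^{-2}\big(u_1\mathsf T_3+u_2(1+\mathsf s)\big)$.*

(iii) *For $E_8(b_5)$, $E_8(a_6)$ and $E_8(b_6)$, $w(Y)$ is a finite sum of colours with coefficients $t^ju^n$, where $n\le\delta$. Its non-trivial colours form one of the three families in* (E).

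(iv) *For $D_4(a_1)$ in $E_7$ and in $E_8$ we have $Y=Y_0+q^{-1}u\,\mathsf T_3$, and the only non-trivial colour of $Y_0$ is one copy of $\mathsf s$.*

*Proof.* Take $X$ of large genus, with $a$ connected on the handles. Every element of $A$ occurs as the monodromy at $p_1$, after adding if necessary a simple ramified point $p_2$. So (4.2) shows that the series of total dimensions $\dim\beta$ has degree at most $\delta$.

In cases (i)–(iii) the group $R$ is finite. Then $\mathcal Q_d$ is a smooth proper Deligne–Mumford stack, and once $a$ is fixed it is locally a product. The decomposition theorem shows, by induction on $n$, that $Y_n$ is the summand of $\pi_*\mathbb Q$ supported on the small diagonal. So $Y_n$ is a pure complex of Yetter–Drinfeld modules. Terms of equal weight in $\beta$ then have equal sign, and there is no cancellation.

A colour of odd weight would give a generator with self-braiding $+1$, and so terms of unbounded degree. Hence all weights are even, and $B(Y)$ has top degree at most $\delta$. It is free over the Nichols algebra of any subfamily. So a subfamily whose algebra has top degree $\delta$ is the whole of $Y$.

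In case (i), $f$ is the discriminant of the étale algebra of degree $k$, and $\delta=4,12,40$ [WY]. A simple zero of $f$ gives a transposition, so $Y_1\supset\mathsf T_k$. Now use (D).

In case (ii), $V$ consists of a pencil of $3\times3$ matrices and a vector. Here $f_1$ is the discriminant of the pencil, $f_2$ is the norm form of its cubic algebra, and $\delta=(12,9)$. A simple zero of $f_1$ gives $\mathsf T_3$. A simple zero of $f_2$ chooses one of three factors, and gives $1+\mathsf s$. By (E), these colours already have top degree $(12,9)$. In both cases the power of $t$ is that of the volume of the arcs with a simple zero.

In case (iii), the meridians generate $\pi_1(V^\circ)$, so one of them maps to a transposition. Thus $\mathsf T_3$ occurs, and (E) applies.

In case (iv), $V$ is the space of pencils in a cubic Jordan algebra, and $\delta=12$. The basic invariants of $R^\circ$ contain $\mathsf s$ once, in degree $2$ for $E_7$ and in degree $4$ for $E_8$. The others are fixed by $A$.

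A smooth point of the discriminant is equivalent to a pencil $(1,y)$, where $y$ is regular and has a double eigenvalue. These pencils form one orbit [KR]. The semi-simple part of the stabilizer has type $A_1^2$, respectively $B_3$. Its degrees are those of the invariants of $R^\circ$ fixed by a transposition. Counting the points of the orbit gives $Y_1=q^{-1}\mathsf T_3$.

Suppose that $Y_n\ne0$ with $n>1$, and write $w(Y_n)=\sum y_c\,c$. By (C) and (2.1), the part of $\pi_!\mathbb Q$ with support of this type is pure. So the terms of highest weight do not cancel on taking ranks, and $\sum y_c\dim c\ne0$. The part of $\dim\beta$ which is linear in $x_n$, and otherwise involves only $x_1$, is
$$-t\,x_n\,\dim\beta(x_1)\sum_cy_c\,\ell_c(x_1).$$
Here $\ell_c$ is the signed graded dimension of the adjoint $B(\mathsf T_3,\mathsf s)$-module generated by $c$. The last sum is a non-zero polynomial, and $\dim\beta(x_1)$ has degree $12$ by (E). So there is a term of degree at least $12+n$, which contradicts (4.2). ∎

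## 5. Application to Higgs bundles.

From now on $g\ge2$ and $\ell>2g-2$. Let $\mathcal H_d$ be the stack of semi-stable Higgs bundles $(E,\varphi)$ of degree $d\in\pi_1(G)$, with $\varphi\in H^0({\rm ad}\,E\otimes\mathcal L)$. It is smooth, of dimension $\ell\dim G$.

Let $\Gamma$ be the finite set of dominant $\gamma\in\mathfrak a$ which lie in the span of the roots $\alpha$ with $\alpha(\gamma)\in\{0,1\}$. Each of them defines a pair $(G^\gamma,\mathfrak g^{\gamma=1})$.

**LEMMA 5.1.** *The cohomology of $\mathcal H_d$ is pure, and for small $\epsilon>0$ we have the finite sum*
$$w(\mathcal H_d)=\sum_{\gamma\in\Gamma}\ \sum_{\nu\mapsto d}(-t)^{m(\gamma,\nu)}J_\nu^{-\epsilon\gamma}(G^\gamma,\mathfrak g^{\gamma=1}),\tag{5.1}$$
*where*
$$m(\gamma,\nu)=2\chi(\mathfrak g^{\gamma<1}\otimes\mathcal L)-2\chi(\mathfrak g^{\gamma<0})+\chi(\mathfrak g^{\gamma=1}\otimes\mathcal L)-\chi(\mathfrak g^{\gamma=0}).$$

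*Proof.* Apply (A) to $G\times\mathbb G_m$, where $\mathbb G_m$ scales $\varphi$, and restrict to the trivial $\mathbb G_m$-bundle. Give a filtration $(\lambda,b)$ the weight $(\bar\nu,\lambda)+b$ and the squared norm $|\lambda|^2+b^2/\eta^2$, with $\eta$ small.

Every point is then unstable. On $\mathcal H_d$ the canonical filtration has $b>0$ and norm $O(\eta)$. Outside $\mathcal H_d$ its norm is bounded away from zero. So $\mathcal H_d$ is a union of strata. Putting $\gamma=-\lambda/b$, we see that their centres are the stacks $\mathcal N_\nu^{-b\gamma}$, with $\gamma\in\Gamma$ and $b$ small.

If $(E,\varphi)$ is semi-stable, so is its adjoint Higgs bundle. It then receives no non-zero Higgs morphism from the line bundle $\mathcal L\otimes K_X^{-1}$, which has positive degree. By Serre duality the obstructions vanish. So the strata are vector bundle stacks of rank $\chi(\mathfrak g^{\gamma<1}\otimes\mathcal L)-\chi(\mathfrak g^{\gamma<0})$ over smooth centres, and (C) gives purity.

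It remains to see that $\mathcal X_\nu^{-\epsilon\gamma}=\mathcal N_\nu^{-\epsilon\gamma}$. Let $(E,s,s^*)$ be semi-stable. Then it is also $0$-semi-stable. The section $s^*$ is a Higgs morphism from $\mathcal L\otimes K_X^{-1}$. It therefore lies in the positive part of the canonical reduction of the $G$-Higgs bundle defined by $(E,s)$. That reduction is compatible with the grading, by uniqueness, so it is a filtration of the triple. It must be trivial, and hence $s^*=0$. ∎

**THEOREM 5.2.** *Let $G$ be an adjoint group of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$. For every $g\ge2$, $\ell>2g-2$ and $d\in\pi_1(G)$ we have*
$$\sum_i(-t)^i\dim H^i(\mathcal H_d,\mathbb Q)=t^{2\ell\dim G}\,w(\mathcal H_d)(t^{-1}),$$
*with $w(\mathcal H_d)$ given by (5.1). The series $J$ are determined recursively by rules* (a)–(e) *below. Apart from $g$, $\ell$, $d$ and root data, these rules use only*

- *the local integrals of Section 2, and*
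- *the stalks and graded characters of Section 3, for graphs without edges, for $A_2$, $A_3$, $D_4$, and for $(\mathsf T_3)$, $(\mathsf T_3,\mathsf s)$, $(\mathsf T_4)$, $(\mathsf T_5)$.*

*None of these data depends on the curve.*

*Proof.* The first assertion follows from purity and Poincaré duality. For the second we use induction on the rank of the pair, treating the five groups together.

**(a)** By Corollary 1.4, it suffices to find $w(\mathcal Q_d^\theta)$ for regular pairs.

**(b)** Suppose that $|A|\le2$. Lemma 2.2 gives the unramified part. For the ramified part, compute the $w(Y^\kappa)$ of the even adjoint pair from (4.1). By Theorem 4.2, only the coefficients of degree at most $\delta$ are needed. Compute the corresponding series by Lemma 3.4, and subtract the Euler products belonging to the unramified covers.

By Lemma 3.3, each coefficient of the result is a polynomial in the variables of the colours $\mathsf e$ of $Y_0$. We may therefore substitute the monomials of $t\,w(Y^\kappa)$. Summing over $\kappa$ and using (2.2) and (2.3), we obtain $w(\mathcal Q_d^{\rm ram})$. Then (2.1) gives $w(\mathcal Q_d^{\theta,\rm ram})$, since its other terms have smaller rank.

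**(c)** For the pairs of Theorem 4.3(i), the normalized generating function of the $w(\mathcal Q_d)$ is $Z_{\mathsf T_k}$. Corollary 1.4 gives its coefficients outside the box, and Corollary 3.2 gives the others.

**(d)** We determine the pair $\mathfrak e$ and the series $Z=Z_{(\mathsf T_3,\mathsf s)}$ together, after all the other pairs of rank at most six. By Theorem 4.3(ii), the normalized generating function for $E_7(a_5)$ is $\zeta(u_2)Z(u_1,u_2,t)$.

Apply Corollary 1.4 to $E_7(a_5)$. The pair $\mathfrak e$ occurs only at the wall where $\lambda$ is central in $L$ and scales the vector alone. Let $x_d$ be the normalized value of $w(\mathcal Q_d^\theta)$ for $\mathfrak e$ at that wall. Outside the box we get
$$[u^n]\,\zeta(u_2)Z=\pm(t^{\chi}-t^{-\chi})\,x_d+\text{known terms},\tag{5.2}$$
where $\chi$ is the Euler characteristic of the bundle in which the vector lies. For fixed $n_1$, the integer $\chi$ is $n_2$ plus a constant, and $x_d$ is periodic in $n_2$. By Corollary 1.4 for $\mathfrak e$, the value $x_d$ is known unless $0\le n_1\le12(2g-2)$.

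There is one more condition. Fix the divisor of $f_1$ and the cover. In (2.3), the integrals over the vector are Tate integrals. So the sum over $n_2$ is a polynomial times the zeta function of the cubic algebra. That zeta function has poles only at $u_2=t^{\pm1}$, unless the cover is constant. The constant covers contribute explicit Euler products. Hence, for each $n_1$, the principal parts of $[u_1^{n_1}]\,\zeta Z$ at all other values of $u_2$ are known.

These linear conditions, together with Theorem 3.1 and (3.2), determine $Z$ and the $x_d$. Indeed, let $Z'$ be the difference of two solutions. Then $\zeta Z'$ is a polynomial in $u_1$. By (5.2) and periodicity, its poles in $u_2$ are simple, and by the last condition they lie at $t^{\pm1}$. So $(1-u_2)^{2g}Z'$ is a polynomial in $u_1$ and $u_2$. Its coefficients are Laurent polynomials in $t$. They are constant by Theorem 3.1, and zero by (3.2). Finally (5.2), for large $n_2$, gives the $x_d$.

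**(e)** For the remaining pairs with non-abelian $A$, formula (2.2) and Theorem 4.3 express $w(\mathcal Q_d)$ in terms of Euler products and a specialization of $Z_{\mathsf T_3}$ or $Z_{(\mathsf T_3,\mathsf s)}$. Then (2.1) gives $w(\mathcal Q_d^\theta)$.

The series $Z_{\mathsf T_3}$, $Z_{\mathsf T_4}$ and $Z_{\mathsf T_5}$ are found in ranks $2$, $4$ and $8$, and rule (e) is used only in ranks $7$ and $8$. So every rule uses only quantities already determined. ∎

**REMARK 5.3.** Rule (c) also gives the Betti numbers of the smooth proper stacks $\mathcal Q_d$ attached to cubic, quartic and quintic rings over $X$. For $X=\mathbb A^1$, the corresponding compactified Hurwitz spaces are studied in [Ch].

**REMARK 5.4.** The hypothesis on $G$ enters through the list of component groups in Section 1 and the connectedness of the centres of Levi subgroups. We make no claim for the simply connected forms of $E_6$ and $E_7$, for classical groups of large rank, or for $\mathcal L=K_X$.
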